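\documentclass[a4paper, 11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\st}{\,:\,}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title[Isoperimetric regions and scalar curvature]{Isoperimetric regions of every volume in asymptotically flat and asymptotically hyperbolic manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 49Q20; Secondary: 53C21, 53C42}
\keywords{Isoperimetric region, isoperimetric profile, set of finite perimeter, concentration--compactness, scalar curvature, Hawking mass, Gauss--Bonnet formula}

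\begin{document}

\begin{abstract}
Let \(M\) be a complete manifold of dimension \(n \ge 3\) which approaches at infinity the simply connected space of constant curvature \(K \le 0\). We prove that if its scalar curvature is at least \(n(n-1)K\) outside a compact set, then \(M\) contains an isoperimetric region of every volume. This applies to asymptotically flat manifolds of nonnegative scalar curvature, for which the result was known when \(n = 3\), and to asymptotically hyperbolic manifolds. The proof rests on a sharp local isoperimetric comparison theorem for the scalar curvature. It uses neither decay rates nor the positive mass theorem.
\end{abstract}

\maketitle

\section{Introduction}

If \((M, g)\) is a smooth, complete, connected and noncompact Riemannian manifold of dimension \(n \ge 3\), its isoperimetric profile is
\[
  I_M(v) = \inf \bigl\{ P(E) \st E \subset M \text{ and } \abs{E} = v \bigr\},
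\]
where \(\abs{E}\) is the volume of \(E\) and \(P(E) = \int_M \abs{D\chi_E}\) its perimeter. A set that achieves this infimum is an \emph{isoperimetric region}. Such a set need not exist, because a minimizing sequence can lose volume at infinity. We ask whether a lower bound on the scalar curvature \(S\) is enough to ensure existence.

The question arises in general relativity for \emph{asymptotically flat} manifolds. By this we only mean that, outside a compact set, \(M\) consists of finitely many copies of the exterior of a ball of \(\R^n\), on which \(g_{ij} - \delta_{ij}\) and its first two derivatives tend to \(0\) at infinity.

When \(n = 3\) and \(S \ge 0\), and under the usual decay assumptions, Y.~Shi \cite{Shi} proved that \(I_M\) lies strictly below the Euclidean profile unless \(M = \R^3\). From his argument, A.~Carlotto, O.~Chodosh and M.~Eichmair \cite[proposition K.1]{CCE} obtained isoperimetric regions of every volume; see \cite{AFNP} for related results on continuous metrics. These works use the monotonicity of the Hawking mass along the inverse mean curvature flow \cite{HI}, and hence the Gauss--Bonnet formula for surfaces.

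In higher dimensions, M.~Eichmair and J.~Metzger \cite{EM} proved existence for large volumes when \(g\) is asymptotic to a Schwarzschild metric of positive mass. A.~Mondino and S.~Nardulli \cite{MN} proved it for small volumes when \(S\) is positive somewhere, and for all volumes when the \emph{Ricci} curvature is nonnegative. The last condition forces an asymptotically flat manifold to be \(\R^n\). To our knowledge, existence for all volumes under the assumption \(S \ge 0\) was open in every dimension \(n \ge 4\). We settle this question.

\begin{theorem}
\label{thmFlat}
Let \(n \ge 3\) and let \(M\) be asymptotically flat. If \(S \ge 0\) outside a compact set, then \(I_M(v)\) is achieved for every \(v > 0\).
\end{theorem}

\bigbreak

The manifold \(M\) is \emph{asymptotically hyperbolic} if it is the interior of a compact manifold with boundary and \(g = x^{-2}\Bar{g}\), where \(x\) is a defining function of the boundary, \(\Bar{g}\) is a \(\mathcal{C}^2\) metric up to the boundary, and \(\abs{dx}_{\Bar{g}} = 1\) on the boundary. For \(n = 3\) and \(S \ge -6\), isoperimetric regions have been studied under more restrictive asymptotics by O.~Chodosh \cite{Chodosh} and by D.~Ji, Y.~Shi and B.~Zhu \cite{JSZ}, again by means of the Hawking mass. The case \(\Ric \ge -(n-1)\) is covered by \cite{MN}.

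\begin{theorem}
\label{thmHyperbolic}
Let \(n \ge 3\) and let \(M\) be asymptotically hyperbolic. If \(S \ge -n(n-1)\) outside a compact set, then \(I_M(v)\) is achieved for every \(v > 0\).
\end{theorem}

Both statements follow from a single one. For \(K \le 0\), let \(\mathbf{M}_K\) be the complete simply connected space of curvature \(K\), and let \(I_K\) be its profile. Normal coordinates identify \(\mathbf{M}_K\) with \((\R^n, g_K)\), and \(B_R\) denotes the closed ball of radius \(R\) about \(0\). We call \(M\) \emph{asymptotic to \(\mathbf{M}_K\)} when the following holds: for all \(R, \varepsilon > 0\), every point outside some compact set is the image of \(0\) under a smooth embedding \(\Theta \colon B_R \to M\) with \(\norm{\Theta^* g - g_K}_{\mathcal{C}^2(B_R)} \le \varepsilon\). For \(K = 0\), this class also contains the asymptotically locally Euclidean and the asymptotically conical manifolds.

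\begin{theorem}
\label{thmGeneral}
Let \(n \ge 3\), \(K \le 0\), and let \(M\) be asymptotic to \(\mathbf{M}_K\). If \(S \ge n(n-1)K\) outside a compact set, then \(I_M(v)\) is achieved for every \(v > 0\).
\end{theorem}

We also obtain a strict inequality and compactness.

\begin{theorem}
\label{thmStrict}
Under the assumptions of theorem~\ref{thmGeneral}, suppose that there is no compact set outside which \(g\) has constant sectional curvature \(K\). Then, for every \(v > 0\),
\[
  I_M(v) < I_K(v),
\]
and every minimizing sequence for \(I_M(v)\) has a subsequence that converges in \(\mathrm{L}^1(M)\).
\end{theorem}

An end with nonzero ADM mass is not flat near infinity. Theorem~\ref{thmStrict} therefore extends Shi's inequality to manifolds of positive mass in all dimensions.

\bigbreak

We follow the scheme that V.~Bouchez and J.~Van Schaftingen \cite{BVS} used for Poincar\'e--Sobolev inequalities in \(\mathrm{BV}\), in the tradition of T.~Aubin and P.-L.~Lions. Concentration--compactness shows that any loss of compactness costs as much as a ball of the model space. The scalar curvature then provides a nearly round set which costs less. In \cite{BVS} this set is a shrinking geodesic ball about a point where \(S > 0\). Here the volume is prescribed and \(S - n(n-1)K\) may vanish identically, so that terms quadratic in the curvature decide the sign. The following local result shows that the sign is always favourable.

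\begin{theorem}
\label{thmLocal}
Let \(n \ge 3\), \(K \le 0\) and \(R > 0\). There exists \(\varepsilon > 0\) with the following property. Let \(g\) be a smooth metric on \(B_{2R}\) such that
\[
  \norm{g - g_K}_{\mathcal{C}^2(B_{2R})} \le \varepsilon \qquad \text{and} \qquad S_g \ge n(n-1)K,
\]
and let \(0 < v \le \abs{B_R}_{g_K}\). Then there is a smooth domain \(\Omega \ni 0\), with closure in the interior of \(B_{2R}\), such that
\[
  \abs{\Omega}_g = v \qquad \text{and} \qquad P_g(\Omega) \le I_K(v).
\]
The inequality is strict unless \(g\) has constant sectional curvature \(K\) on \(\Omega\).
\end{theorem}

Some smallness assumption is needed in general. The product of the unit sphere \(\Sp^2\) with the hyperbolic plane has \(S = 0\), and its profile grows linearly. As \(v \to 0\), the influence of the curvature on the profile has been described by O.~Druet \cite{Druet} and S.~Nardulli \cite{Nardulli2009}. L.~Cheng \cite{Cheng} showed that an open set with \(S \ge 0\) on which the Euclidean isoperimetric inequality holds is flat. These results concern arbitrarily small sets, whereas theorem~\ref{thmGeneral} requires a set of given volume.

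To prove theorem~\ref{thmLocal}, we foliate a ball by spheres whose mean curvature is constant up to a first spherical harmonic, as in \cite{Ye, PX, Nardulli2009}. We then follow the Hawking mass of the leaves, as H.~Bray \cite{Bray} did for isoperimetric surfaces when \(n = 3\). For \(n \ge 4\), the total scalar curvature of a leaf can exceed that of the round sphere of equal area. The new point is that the variation of the speed along the leaf outweighs this excess (proposition~\ref{propSphere}). A similar balance between a gradient term and a conformal change underlies the dimension reduction of R.~Schoen and S.-T.~Yau \cite{SY}.

\section{Preliminaries}

Throughout the paper, \(m = n-1\) and \(\sigma\) is the round metric of \(\Sp^m \subset \R^n\). The coordinate functions on \(\Sp^m\) are \(\theta_1, \dots, \theta_n\), and a function on \(\Sp^m\) is \emph{affine} if it is a linear combination of \(1, \theta_1, \dots, \theta_n\). We write \(\av{f}_\gamma\) for the mean value of \(f\) with respect to a metric \(\gamma\).

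In polar coordinates, \(g_K = dr^2 + s(r)^2 \sigma\), with \(s(0) = 0\) and \(s' = \sqrt{1 - Ks^2}\). Geodesic balls are isoperimetric in \(\mathbf{M}_K\). Hence
\begin{equation}
\label{eqModel}
  I_K'(v) = \frac{m}{\rho}\sqrt{1 - K\rho^2} \qquad \text{when } I_K(v) = \abs{\Sp^m}\rho^m.
\end{equation}
In particular, \(I_K\) is increasing, concave and subadditive.

For sets of finite perimeter we refer to \cite{Maggi}. If \(E \subset M\) has finite volume and perimeter, and if \(V(r) = \abs{E \setminus B(x, r)}\), then for almost every \(r > 0\),
\begin{equation}
\label{eqCut}
  P\bigl(E \cap B(x, r)\bigr) + P\bigl(E \setminus B(x, r)\bigr) = P(E) - 2V'(r).
\end{equation}

Let \(M\) be asymptotic to \(\mathbf{M}_K\). It can be covered with bounded overlap by small balls on which the relative isoperimetric inequality holds with a uniform constant. Summing over these balls, we find \(\delta_0, C > 0\) such that
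\begin{equation}
\label{eqSpread}
  \abs{F} \le C\delta^{\frac{1}{n}} P(F) \qquad \text{whenever } \sup_{x \in M} \abs{F \cap B(x, 1)} \le \delta \le \delta_0.
\end{equation}

The next lemma is known; see \cite{Nardulli2014, MN}. We include its short proof.

\begin{lemma}
\label{lemmaInfinity}
Let \(M\) be asymptotic to \(\mathbf{M}_K\). If the sets \(F_j\) eventually avoid every compact set and \(\abs{F_j} \to w > 0\), then \(\liminf_{j \to \infty} P(F_j) \ge I_K(w)\).
\end{lemma}

\begin{proof}
We may assume that \(P(F_j)\) is bounded and that \(\abs{F_j} \le 2w\). Fix a small \(\delta > 0\). As long as the remaining part of \(F_j\) has volume larger than \(\delta\) in some ball \(B(x, 1)\), remove its intersection with \(B(x, r)\). By \eqref{eqCut}, we can choose \(r \in (1, 1 + \delta^{-2})\) so that this cut adds at most \(4w\delta^2\) to the total perimeter. The procedure stops after at most \(2w/\delta\) steps, and thus adds at most \(8w^2\delta\) in all. By \eqref{eqSpread}, what is left has volume at most \(C\delta^{1/n}\).

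When \(j\) is large, each removed piece \(G\) lies in a chart in which \(g\) is as close to \(g_K\) as we wish. Therefore \(P(G) \ge (1 - o(1)) I_K(\abs{G})\). By subadditivity,
\[
  \liminf_{j \to \infty} P(F_j) + 8w^2\delta \ge I_K\bigl(w - C\delta^{\frac{1}{n}}\bigr),
\]
and we let \(\delta \to 0\).
\end{proof}

\section{Isoperimetric regions on noncompact manifolds}

\subsection{Existence by concentration--compactness}
We first reduce the problem to the construction of test sets near infinity. The splitting of minimizing sequences used below goes back to M.~Ritor\'e and C.~Rosales \cite{RR}. The replacement of the lost volume by a distant set appears in \cite{MN, CCE}.

\begin{proposition}
\label{propSufficient}
Let \(M\) be asymptotic to \(\mathbf{M}_K\) and let \(v > 0\). Assume that for every \(w \in (0, v]\), the complement of every compact set contains a set \(\Omega\) with
\begin{equation}
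\label{eqTest}
  \abs{\Omega} = w \qquad \text{and} \qquad P(\Omega) \le I_K(w).
\end{equation}
Then \(I_M(v)\) is achieved. If the inequality in \eqref{eqTest} can always be taken strict, then every minimizing sequence has a subsequence that converges in \(\mathrm{L}^1(M)\).
\end{proposition}

\begin{proof}
Let \((E_j)\) be a minimizing sequence. Up to a subsequence, it converges in \(\mathrm{L}^1_{\mathrm{loc}}\) to a set \(E\). Put \(w = v - \abs{E}\). If \(w = 0\), the convergence holds in \(\mathrm{L}^1(M)\), and \(E\) is a minimizer by lower semicontinuity.

Suppose that \(w > 0\), and fix \(o \in M\). Let \(r_j \to \infty\) so slowly that
\[
  \abs{(E_j \triangle E) \cap B(o, r_j + 1)} \to 0.
\]
The volume of \(E_j\) between the radii \(r_j\) and \(r_j + 1\) then tends to \(0\). We cut \(E_j\) at a suitable intermediate radius and deduce from \eqref{eqCut} and lemma~\ref{lemmaInfinity} that
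\begin{equation}
\label{eqSplit}
  I_M(v) \ge P(E) + I_K(w).
\end{equation}
If \(E'\) is bounded and \(\abs{E'} = \abs{E}\), adding a distant test set to \(E'\) gives \(I_M(v) \le P(E') + I_K(w)\). Thus \(P(E) \le P(E')\).

We claim that \(E\) is bounded, up to a null set. Otherwise \(V(r) = \abs{E \setminus B(o, r)}\) is positive for all \(r\). Choose a compactly supported vector field with nonzero flux through the boundary of \(E\). For large \(r\), its flow deforms \(E \cap B(o, r)\) into a bounded set of volume \(\abs{E}\), and changes the perimeter by at most \(CV(r)\). Hence \(P(E) \le P(E \cap B(o, r)) + CV(r)\). By \eqref{eqSpread} and \eqref{eqCut}, for almost every large \(r\),
\[
  cV(r)^{1 - \frac{1}{n}} \le P\bigl(E \setminus B(o, r)\bigr) \le -2V'(r) + CV(r).
\]
Since \(V(r) \to 0\), the derivative of \(V^{1/n}\) is eventually bounded above by a negative constant. This is impossible.

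We can now take \(\Omega\) as in \eqref{eqTest} at positive distance from \(E\). By \eqref{eqSplit}, the set \(E \cup \Omega\) achieves \(I_M(v)\). A strict inequality in \eqref{eqTest} would give \(P(E \cup \Omega) < I_M(v)\), so in that case \(w = 0\).
\end{proof}

\subsection{A substitute for the Gauss--Bonnet formula}
To a metric \(\gamma\) on \(\Sp^m\) we associate the operator
\[
  L_\gamma = -\Delta_\gamma + \tfrac{1}{2} S_\gamma - \tfrac{1}{2} m(m+1).
\]
Thus \(L_\sigma = -\Delta_\sigma - m\), so that \(L_\sigma 1 = -m\) and \(L_\sigma \theta_i = 0\). In the next statement, \(\gamma\) will be the rescaled metric of a leaf and \(u\) its normalized speed.

\begin{proposition}
\label{propSphere}
For \(m \ge 2\) there exist \(\varepsilon_0, c, C > 0\) with the following property. Let \(\gamma\) be a smooth metric on \(\Sp^m\) with the same volume as \(\sigma\), and let \(u\) be a smooth function with \(\av{u}_\gamma = 1\). Assume that
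\[
  \norm{\gamma - \sigma}_{\mathcal{C}^{1, 1/2}} + \norm{u - 1}_{\mathcal{C}^1} \le \varepsilon \le \varepsilon_0.
\]
Then there are a number \(D \ge 0\) and functions \(\phi_0, \dots, \phi_n\) such that, for \(1 \le i \le n\),
\begin{gather}
  \av{\phi_0}_\gamma = 1, \qquad \av{\phi_i}_\gamma = 0, \qquad \abs{\phi_0 - 1} + \abs{\phi_i - \theta_i} \le C\varepsilon, \notag\\
  \label{eqMonopole}
  \av{\phi_0 (L_\gamma u + m)}_\gamma \le -cD,\\
  \label{eqDipole}
  \abs{\av{\phi_i (L_\gamma u + m)}_\gamma} \le CD.
\end{gather}
If \(D = 0\), then \(\gamma\) is isometric to \(\sigma\).
\end{proposition}

The proof requires a normal form for \(\gamma\), which is a variant of D.~Ebin's slice theorem \cite{Ebin}.

\begin{lemma}
\label{lemmaSlice}
If \(\gamma\) is smooth and \(\norm{\gamma - \sigma}_{\mathcal{C}^{1, 1/2}} \le \varepsilon\) with \(\varepsilon\) small, then there is a smooth diffeomorphism \(\Psi\), within \(C\varepsilon\) of the identity in \(\mathcal{C}^{2}\), such that
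\[
  \Psi_* \gamma = e^{2\psi}(\sigma + k), \qquad \tr_\sigma k = 0, \qquad \Div_\sigma k = 0, \qquad \av{\psi\theta_i}_\sigma = 0,
\]
and \(\norm{\psi}_{\mathcal{C}^1} + \norm{k}_{\mathcal{C}^1} \le C\varepsilon\).
\end{lemma}

\begin{proof}
For a small tangent field \(X \in \mathcal{C}^{2, 1/2}\), set
\[
  \Psi_X(\theta) = \frac{\theta + X(\theta)}{\abs{\theta + X(\theta)}}, \qquad \sigma_X = \Psi_X^* \sigma.
\]
Define \(\psi_X\) and \(k_X\) by \(\gamma = e^{2\psi_X}(\sigma_X + k_X)\) and \(\tr_{\sigma_X} k_X = 0\). Let \(\Pi\) be the \(\mathrm{L}^2(\sigma)\) projection on the orthogonal complement of the conformal Killing forms of \(\sigma\). The map
\[
  (X, \gamma) \longmapsto \bigl(\Pi \Div_{\sigma_X} k_X,\ \av{\psi_X \Psi_X}_{\sigma_X}\bigr) \in \Pi\,\mathcal{C}^{0, 1/2} \times \R^n
\]
is smooth on a neighbourhood of \((0, \sigma)\) in \(\mathcal{C}^{2, 1/2} \times \mathcal{C}^{1, 1/2}\), and it vanishes at that point. Its derivative in \(X\) there is
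\[
  X \longmapsto -\bigl(\Div (\mathcal{L}_X \sigma)^\circ,\ \tfrac{1}{m}\av{\theta \Div X}_\sigma\bigr),
\]
where \({}^\circ\) denotes the trace-free part. The first component is elliptic and self-adjoint, and its kernel consists of the conformal Killing fields. It is therefore onto. The fields \(\nabla\theta_i\) lie in this kernel, and the second component maps them to a basis of \(\R^n\).

The implicit function theorem thus gives a zero \(X\) of norm at most \(C\varepsilon\), which is smooth by elliptic regularity. The form \(\Div_{\sigma_X} k_X\) is then conformal Killing for \(\sigma\). Since \(k_X\) is trace-free, this form is also \(\mathrm{L}^2(\sigma_X)\)-orthogonal to the conformal Killing forms of \(\sigma_X\). These are uniformly close to those of \(\sigma\), so it vanishes. We take \(\Psi = \Psi_X\).
\end{proof}

\begin{proof}[Proof of proposition~\ref{propSphere}]
By lemma~\ref{lemmaSlice}, we may assume that \(\gamma = e^{2\psi}(\sigma + k)\), with \(\psi\) and \(k\) as in that lemma. Derivatives without a subscript refer to \(\sigma\). Set
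\[
  \eta = (\psi, k), \qquad D = \av{\abs{\eta}^2 + \abs{\nabla\eta}^2}_\sigma \le C\varepsilon^2.
\]
If \(D = 0\), then \(\gamma = \sigma\). The volume elements are related by
\[
  d\gamma = \bigl(1 + m\psi + O(\abs{\eta}^2)\bigr)\,d\sigma.
\]
As the volumes agree, \(\av{\psi}_\sigma\) and \(\av{\psi}_\gamma\) are both \(O(D)\). The function \(\psi_0 = \psi - \av{\psi}_\sigma\) is orthogonal to the affine functions, and so
\begin{equation}
\label{eqGap}
  Q := \av{\abs{\nabla\psi_0}^2 - m\psi_0^2}_\sigma \ge c\,\av{\psi_0^2 + \abs{\nabla\psi_0}^2}_\sigma.
\end{equation}

\emph{Linearization.}
The scalar curvature has the structure
\begin{equation}
\label{eqStructure}
  S_\gamma\,d\gamma = \Bigl(\Div\bigl(F_1(\eta)[\nabla\eta]\bigr) + F_2(\eta)[\nabla\eta, \nabla\eta] + F_0(\eta)\Bigr)\,d\sigma,
\end{equation}
with smooth coefficients \(F_0, F_1, F_2\). The part of \(S_\gamma\) that is linear in \(\eta\) is \(-2(m-1)(\Delta + m)\psi\). For \(\xi \in \{1, \theta_1, \dots, \theta_n\}\), the Hessian of \(\xi\) is a multiple of \(\sigma\), so that \(\Div(k\nabla\xi) = 0\). Up to an error \(O(D)\) due to the replacement of \(\psi\) by \(\psi_0\), the linear part of \(L_\gamma\xi\) is therefore
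\[
  L'\xi = 2\psi_0 \Delta\xi - (m-2)\nabla\psi_0 \cdot \nabla\xi - (m-1)\,\xi\,(\Delta + m)\psi_0.
\]
Let \(\zeta\) satisfy \(\abs{\zeta} \le 1\) and \(\norm{\zeta}_{\mathrm{H}^1}^2 \le CD\). Then, for every smooth \(w\),
\begin{equation}
\label{eqLinear}
  \bigl\langle w\,\bigl(L_\gamma(\xi + \zeta) - L_\sigma\xi\bigr)\bigr\rangle_\gamma
  = \av{w\,(L'\xi + L_\sigma\zeta)}_\sigma + O\bigl(\norm{w}_{\mathcal{C}^1} D\bigr).
\end{equation}
Indeed, integrate by parts once in the Laplacian and in the divergence term of \eqref{eqStructure}. The terms of order at least two in \((\eta, \zeta)\) are then bounded pointwise by
\[
  C(\abs{w} + \abs{\nabla w})\bigl(\abs{\eta}^2 + \abs{\nabla\eta}^2 + \zeta^2 + \abs{\nabla\zeta}^2\bigr).
\]

\emph{Proof of \eqref{eqMonopole}.}
Let \(\phi_0 = 1 + \zeta_0\), where \(\zeta_0 = -(m-1)(\psi - \av{\psi}_\gamma)\). The function \(L'1 + L_\sigma\zeta_0\) is a constant of size \(O(D)\). Since \(\av{u - 1}_\gamma = 0\), formula \eqref{eqLinear} with \(w = u - 1\) gives \(\av{(u-1)L_\gamma\phi_0}_\gamma = O(\varepsilon D)\). By the symmetry of \(L_\gamma\),
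\[
  \av{\phi_0(L_\gamma u + m)}_\gamma = \tfrac{1}{2}\bigl\langle (1 + \zeta_0)\bigl(S_\gamma - m(m-1)\bigr)\bigr\rangle_\gamma + O(\varepsilon D).
\]
The round metric is a critical point of the total scalar curvature at fixed volume. The classical formula for the second variation \cite[section 4.G]{Besse} gives
\[
  \av{S_\gamma - m(m-1)}_\gamma = (m-1)(m-2)\,Q - \tfrac{1}{4}\av{\abs{\nabla k}^2 + 2\abs{k}^2}_\sigma + O(\varepsilon D),
\]
and the linearization of \(S_\gamma\) gives
\[
  \bigl\langle\zeta_0\bigl(S_\gamma - m(m-1)\bigr)\bigr\rangle_\gamma = -2(m-1)^2\,Q + O(\varepsilon D).
\]
In both formulas the bound on the remainder comes from \eqref{eqStructure}: after an integration by parts, the terms of order at least three are bounded by \(C\abs{\eta}(\abs{\eta}^2 + \abs{\nabla\eta}^2)\). Altogether,
\[
  \av{\phi_0(L_\gamma u + m)}_\gamma = -\frac{m(m-1)}{2}\,Q - \frac{1}{8}\av{\abs{\nabla k}^2 + 2\abs{k}^2}_\sigma + O(\varepsilon D).
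\]
In view of \eqref{eqGap}, this proves \eqref{eqMonopole} when \(\varepsilon_0\) is small.

\emph{Proof of \eqref{eqDipole}.}
We first check that \(L'\theta_i\) is orthogonal to the affine functions. Its mean is a multiple of \(\av{\psi_0\theta_i}_\sigma = 0\). Next, let \(J = \av{\psi_0\theta_i\theta_j}_\sigma\). From the identities
\[
  \nabla\theta_i \cdot \nabla\theta_j = \delta_{ij} - \theta_i\theta_j, \qquad \Delta(\theta_i\theta_j) = 2\delta_{ij} - 2(m+1)\theta_i\theta_j,
\]
we get \(\av{\theta_j\nabla\psi_0 \cdot \nabla\theta_i}_\sigma = (m+1)J\) and \(\av{\theta_i\theta_j(\Delta + m)\psi_0}_\sigma = -(m+2)J\). Consequently,
\[
  \av{\theta_j L'\theta_i}_\sigma = \bigl(-2m - (m-2)(m+1) + (m-1)(m+2)\bigr)J = 0.
\]

There is thus a unique \(\zeta_i\), orthogonal to the affine functions, such that \(L_\sigma\zeta_i = -L'\theta_i\). The function \(L_\sigma(\zeta_i + (m-1)\theta_i\psi_0)\) contains no second derivative of \(\psi_0\), and it is bounded by \(C(\abs{\psi_0} + \abs{\nabla\psi_0})\). Elliptic estimates give \(\norm{\zeta_i}_{\mathrm{H}^1}^2 \le CD\) and \(\abs{\zeta_i} \le C\varepsilon\). By \eqref{eqLinear} with \(w = u\),
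\[
  \av{(\theta_i + \zeta_i)L_\gamma u}_\gamma = O(D) \qquad \text{and} \qquad \av{L_\gamma u}_\gamma = O(1).
\]
Moreover,
\[
  \av{\theta_i + \zeta_i}_\gamma = m\av{\psi\theta_i}_\sigma + \av{\zeta_i}_\sigma + O(D) = O(D).
\]
Hence \(\phi_i = \theta_i + \zeta_i - \av{\theta_i + \zeta_i}_\gamma\) satisfies \eqref{eqDipole}.
\end{proof}

\subsection{Upper estimate on the isoperimetric profile}
In this subsection, \(g\) is a smooth metric on \(B_{2R}\) with \(\norm{g - g_K}_{\mathcal{C}^2} \le \varepsilon\), and constants depend only on \(n\), \(K\) and \(R\). The mean curvature \(H\) is the sum of the principal curvatures, and it is positive on spheres. Our test sets are the pseudo-bubbles of \cite{Ye, PX, Nardulli2009}, which we need for a fixed range of radii.

\begin{lemma}
\label{lemmaFoliation}
If \(\varepsilon\) is small, there is a smooth family \((\varphi_r)_{0 < r \le 3R/2}\) of functions on \(\Sp^m\) such that the mean curvature of
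\[
  \Sigma_r = \bigl\{ r(1 + \varphi_r(\theta))\,\theta \st \theta \in \Sp^m \bigr\}
\]
is an affine function of \(\theta\), and
\[
  \norm{\varphi_r}_{\mathcal{C}^{2, 1/2}} + \norm{r\partial_r\varphi_r}_{\mathcal{C}^1} \le C\varepsilon.
\]
\end{lemma}

\begin{proof}
Define \(g^r\) on \(B_{4/3}\) by \(g^r_{ij}(x) = g_{ij}(rx)\), and define \(g_K^r\) likewise. Then
\begin{equation}
\label{eqScaled}
  \norm{g^r - g_K^r}_{\mathcal{C}^2} + \norm{r\partial_r(g^r - g_K^r)}_{\mathcal{C}^1} \le C\varepsilon.
\end{equation}
Let \(\mathcal{H}(\varphi, \Tilde{g})\) be the mean curvature of the radial graph of \(1 + \varphi\) in a metric \(\Tilde{g}\). For small \(\varphi\), this defines a \(\mathcal{C}^1\) map from \(\mathrm{W}^{2, 2m} \times \mathcal{C}^2\) to \(\mathrm{L}^{2m}\). It involves only \(\Tilde{g}\) and its first derivatives.

Let \(\Pi_0\) be the projection that removes the affine part of a function. We have \(\Pi_0\mathcal{H}(0, g_K^r) = 0\) and
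\[
  \partial_\varphi\mathcal{H}(0, g_K^r) = \frac{r^2}{s(r)^2}\,(-\Delta_\sigma - m).
\]
This operator is invertible on the range of \(\Pi_0\), uniformly in \(r\). The metrics \(g_K^r\), \(0 \le r \le 3R/2\), form a compact subset of \(\mathcal{C}^2\). The implicit function theorem therefore gives a unique small \(\varphi_r = \Pi_0\varphi_r\) with
\begin{equation}
\label{eqPseudo}
  \Pi_0\mathcal{H}(\varphi_r, g^r) = 0,
\end{equation}
and \(\norm{\varphi_r}_{\mathrm{W}^{2, 2m}} \le C\varepsilon\). Since \(\mathrm{W}^{2, 2m} \subset \mathcal{C}^{1, 1/2}\), Schauder estimates give the bound in \(\mathcal{C}^{2, 1/2}\). Since \(g\) is smooth, so is \((r, \theta) \mapsto \varphi_r(\theta)\).

Differentiating \eqref{eqPseudo}, we obtain
\[
  \Pi_0\,\partial_\varphi\mathcal{H}\,[r\partial_r\varphi_r] = -\Pi_0\,\partial_{\Tilde{g}}\mathcal{H}\,[r\partial_r g^r].
\]
The right-hand side vanishes when \(g = g_K\). By \eqref{eqScaled} and the bound on \(\varphi_r\), it is \(O(\varepsilon)\) in \(\mathrm{L}^{2m}\). Hence \(r\partial_r\varphi_r = O(\varepsilon)\) in \(\mathrm{W}^{2, 2m}\).
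\end{proof}

The hypersurfaces \(\Sigma_r\) foliate a punctured neighbourhood of \(0\). Their normal speed is \(1 + O(\varepsilon)\) in \(\mathcal{C}^1(\Sp^m)\), and their normal \(\nu\) makes an angle \(O(\varepsilon)\) with the radial direction. Define the area radius \(\rho\) and the rescaled metric \(\gamma\) by
\[
  \abs{\Sigma_r} = \abs{\Sp^m}\rho^m, \qquad \gamma = \rho^{-2} g|_{\Sigma_r}.
\]
Then \(\rho = s(r)(1 + O(\varepsilon))\). We replace \(r\) by a parameter \(t\) for which the normal speed is \(\rho u\), with \(\av{u}_\gamma = 1\). As \(r \to 0\), we have \(t \to -\infty\). On each leaf, \(\gamma\) and \(u\) satisfy the assumptions of proposition~\ref{propSphere}, with \(C\varepsilon\) in place of \(\varepsilon\).

Let \(y = \theta - \av{\theta}_\gamma\). Since \(H\) is affine, we can write
\[
  \rho H = m\,(h + a \cdot y),
\]
where \(h = s'(r) + O(\varepsilon) \ge \frac{1}{2}\) and \(a = O(\varepsilon) \in \R^n\) depend only on \(t\). Finally, let
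\[
  \mu = 1 - K\rho^2 - h^2.
\]
When \(a = 0\), the number \(\frac{1}{2}\rho^{n-2}\mu\) is the Hawking mass of the leaf. The next proposition shows that \(\mu\) is nonnegative and that it controls the nonconstant part of \(H\).

\begin{proposition}
\label{propMass}
There exists \(\kappa > 0\) such that, if \(\varepsilon\) is small and \(S_g \ge n(n-1)K\), then on every leaf
\[
  \mu \ge \kappa\abs{a}.
\]
If moreover \(\mu = 0\) for all \(t \le t_0\), then \(g\) has constant curvature \(K\) in the domain bounded by the leaf of parameter \(t_0\).
\end{proposition}

\begin{proof}
\emph{The evolution equation.}
A dot denotes the derivative in \(t\) along the normal trajectories. The first variation of the area gives
\begin{equation}
\label{eqRho}
  \frac{\Dot{\rho}}{\rho} = \frac{1}{m}\av{\rho H u}_\gamma = h + O(\varepsilon\abs{a}).
\end{equation}
We have \(\Dot{\theta} = O(\varepsilon)\) and \(\frac{d}{dt}\av{\theta}_\gamma = \av{\Dot{\theta} + \rho H u\,y}_\gamma = O(\varepsilon)\). Thus \(\Dot{y} = O(\varepsilon)\), and
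\begin{equation}
\label{eqLeft}
  \rho\Dot{H} = m(\Dot{h} - h^2) + m(\Dot{a} - ha) \cdot y + O(\varepsilon\abs{a}).
\end{equation}

Let \(A\) be the shape operator of the leaf \(\Sigma\). The variation formula for \(H\) and the Gauss equation read
\begin{gather*}
  \Dot{H} = -\Delta_\Sigma(\rho u) - \bigl(\abs{A}^2 + \Ric(\nu, \nu)\bigr)\rho u,\\
  \abs{A}^2 + \Ric(\nu, \nu) = \tfrac{1}{2}\bigl(S_g - S_\Sigma + \abs{A^\circ}^2 + \tfrac{m+1}{m}H^2\bigr).
\end{gather*}
Introduce
\[
  f = \tfrac{1}{2}\rho^2\bigl(S_g - m(m+1)K + \abs{A^\circ}^2\bigr)u \ge 0, \qquad N = \abs{\mu} + \abs{a}.
\]
Then
\begin{equation}
\label{eqRight}
\begin{split}
  \rho\Dot{H} &= L_\gamma u + \frac{m(m+1)}{2}\bigl(\mu - 2h\,a \cdot y - (a \cdot y)^2\bigr)u - f\\
  &= L_\gamma u + \frac{m(m+1)}{2}\bigl(\mu - 2h\,a \cdot y\bigr) - f + O(\varepsilon N).
\end{split}
\end{equation}
By \eqref{eqRho} and the definition of \(\mu\),
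\[
  \Dot{h} - h^2 = -1 + \mu - \frac{\Dot{\mu}}{2h} + O(\varepsilon\abs{a}).
\]
Comparing \eqref{eqLeft} with \eqref{eqRight}, we arrive at the pointwise identity
\begin{equation}
\label{eqEvolution}
  p - q \cdot y = f - (L_\gamma u + m) + O(\varepsilon N),
\end{equation}
where
\[
  p = \frac{m}{2h}\bigl(\Dot{\mu} + (m-1)h\mu\bigr), \qquad q = m(\Dot{a} + mha)
\]
are constant on each leaf.

\emph{The inequality.}
Fix \(t\), take \(D\) and \(\phi_0, \dots, \phi_n\) from proposition~\ref{propSphere}, and let \(T = \av{f}_\gamma + D\). Observe that \(\av{\phi_0 y_j}_\gamma = O(\varepsilon)\) and \(\av{\phi_i y_j}_\gamma = \frac{1}{n}\delta_{ij} + O(\varepsilon)\). Testing \eqref{eqEvolution} against \(\phi_0\), and then against \(\phi_1, \dots, \phi_n\), we find
\[
  p \ge cT - C\varepsilon(\abs{q} + N), \qquad \abs{q} \le CT + C\varepsilon N.
\]
For small \(\varepsilon\), and with new constants, it follows that
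\begin{equation}
\label{eqSource}
  p \ge c\,(T + \abs{q}) - C\varepsilon N.
\end{equation}
In particular, there is \(\kappa > 0\), independent of \(\varepsilon\), such that
\[
  \Dot{\mu} + (m-1)h\mu \ge \kappa\,\abs{\Dot{a} + mha} - C\varepsilon N.
\]

The function \(Z = \mu - \kappa\abs{a}\) is bounded and locally Lipschitz. We have \(N \le \abs{Z} + (1 + \kappa)\abs{a}\) and, almost everywhere, \(\frac{d}{dt}\abs{a} \le \abs{\Dot{a} + mha} - mh\abs{a}\). For small \(\varepsilon\), this yields
\[
  \Dot{Z} \ge -(m-1)hZ + \kappa h\abs{a} - C\varepsilon N \ge -(m-1)hZ - \tfrac{1}{4}\abs{Z}.
\]
Since \((m-1)h \ge \frac{1}{2}\), we get \(\Dot{Z} \ge \frac{1}{4}\abs{Z}\) almost everywhere on the set where \(Z < 0\). If \(Z\) were negative at some time, it would tend to \(-\infty\) as \(t \to -\infty\). Therefore \(Z \ge 0\).

\emph{The equality case.}
Suppose that \(\mu = 0\) for \(t \le t_0\). Then \(a = 0\) and \(p = q = N = 0\) for these values of \(t\), and \eqref{eqSource} gives \(T = 0\). The leaves are thus round and umbilical, their mean curvature is constant, and \(S_g = n(n-1)K\).

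By the Gauss equation, every plane tangent to a leaf has sectional curvature \((1 - h^2)/\rho^2 = K\). By the Codazzi equation, the components of the curvature tensor with exactly one normal entry vanish. Equation \eqref{eqEvolution} reduces to \((\Delta_\gamma + m)(u - 1) = 0\), so the Hessian of \(u\) is a multiple of \(\gamma\). The Riccati equation
\[
  \Dot{A} = -\nabla^2_\Sigma(\rho u) - \rho u\,\bigl(A^2 + \operatorname{Rm}(\cdot, \nu)\nu\bigr)
\]
then shows that \(\operatorname{Rm}(\cdot, \nu)\nu\) is a multiple of the identity of \(T\Sigma\). This multiple equals \(K\), because \(S_g = n(n-1)K\). By continuity, the curvature is also \(K\) at the origin.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thmLocal}]
Let \(V(t)\) be the volume enclosed by a leaf and \(\mathcal{A}(t)\) its area, and set \(b = \sqrt{1 - K\rho^2}\). Since \(h^2 = b^2 - \mu\), we have \(h \le b - \mu/(2b)\). By \eqref{eqRho} and proposition~\ref{propMass}, for small \(\varepsilon\),
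\[
  \frac{\Dot{\mathcal{A}}}{\Dot{V}} = \av{Hu}_\gamma \le \frac{m}{\rho}\bigl(h + C\varepsilon\abs{a}\bigr) \le \frac{mb}{\rho}\Bigl(1 - \frac{\mu}{4b^2}\Bigr).
\]
Together with \eqref{eqModel}, this gives
\[
  \frac{d}{dt}\bigl(V - I_K^{-1}(\mathcal{A})\bigr) \ge \frac{\mu}{4b^2}\,\Dot{V} \ge 0.
\]
Both \(V\) and \(\mathcal{A}\) tend to \(0\) as \(t \to -\infty\). Hence \(\mathcal{A}(t) \le I_K(V(t))\) for every \(t\). Equality at \(t_0\) forces \(\mu = 0\) for \(t \le t_0\), and then the enclosed domain has constant curvature \(K\) by proposition~\ref{propMass}.

Finally, \(V\) is continuous, and it exceeds \(\abs{B_R}_{g_K}\) at \(r = 3R/2\) when \(\varepsilon\) is small. It therefore takes the value \(v\).
\end{proof}

\subsection{Proof of the existence theorems}

\begin{proof}[Proof of theorem~\ref{thmGeneral}]
Given \(v > 0\), choose \(R\) with \(\abs{B_R}_{g_K} \ge v\), and take \(\varepsilon\) from theorem~\ref{thmLocal}. Every sufficiently distant point of \(M\) is the centre of a chart to which that theorem applies. The images of these charts have bounded diameter, so they can be taken outside any given compact set. This provides the sets \eqref{eqTest}, and proposition~\ref{propSufficient} applies.
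\end{proof}

\begin{proof}[Proof of theorem~\ref{thmStrict}]
We can now centre the charts at points where the sectional curvature is not identically \(K\). The domains of theorem~\ref{thmLocal} contain these centres, so \eqref{eqTest} holds with a strict inequality. The choice \(w = v\) gives \(I_M(v) < I_K(v)\), and the compactness comes from proposition~\ref{propSufficient}.
\end{proof}

\begin{proof}[Proof of theorems~\ref{thmFlat} and \ref{thmHyperbolic}]
Translations in the coordinates at infinity show that an asymptotically flat manifold is asymptotic to \(\mathbf{M}_0\).

In the asymptotically hyperbolic case, take coordinates \((x, z)\) near a boundary point \((0, z_*)\), and let \((x_j, z_j) \to (0, z_*)\). The pull-backs of \(g\) under the maps \((x, z) \mapsto (x_j x, z_j + x_j z)\) converge in \(\mathcal{C}^2_{\mathrm{loc}}(\{x > 0\})\) to \(x^{-2}\Bar{g}(0, z_*)\). This limit is a hyperbolic metric of curvature \(-1\), because \(\abs{dx}_{\Bar{g}} = 1\) at \((0, z_*)\). As the boundary is compact, \(M\) is asymptotic to \(\mathbf{M}_{-1}\).

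Both theorems thus follow from theorem~\ref{thmGeneral}.
\end{proof}

\end{document}
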